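# Boundary blow-up for the critical semilinear elliptic equation in Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct a bounded Lipschitz domain, homeomorphic to a ball, in which $-\Delta u=u^{\frac{n+2}{n-2}}$ has positive Dirichlet solutions of arbitrarily large energy that blow up at a boundary point. We also prove that this cannot happen when the Lipschitz constant is small, in particular in $C^1$ domains.

## 1. Introduction

The solvability of the critical Dirichlet problem
$$
-\Delta u=n(n-2)u^{\frac{n+2}{n-2}},\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,\tag{1.1}
$$
depends on the shape of the bounded domain $\Omega\subset\mathbb R^n$, $n\ge3$. See Pohozaev [Po] for nonexistence in star-shaped domains, Bahri–Coron [BC] for existence in domains with nontrivial homology, and Dancer [Da], Ding [Di] and Passaseo [Pa] for existence in certain contractible domains. Passaseo [Pa] and Clapp–Faya [CF] obtain any prescribed finite number of solutions, in a domain depending on that number. Wei–Yan [WY] obtain infinitely many positive solutions in a fixed domain for certain supercritical exponents.

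In a smooth domain, the solutions of (1.1) are uniformly bounded near the boundary. This follows from a Kelvin transform and the method of moving planes; see Gidas–Ni–Nirenberg [GNN], de Figueiredo–Lions–Nussbaum [FLN] and Han [H]. Together with Schoen's Harnack inequality (see Li–Zhang [LZ]), it bounds the energy of all solutions. A local counterpart is due to Xiong [X]: near an isolated singularity $0$ on a $C^2$ boundary,
$$
u(x)\le C(\gamma)|x|^{-\frac{n-2}2}\quad\text{whenever } d(x)\le\gamma|x|,\quad \gamma<1,\tag{1.2}
$$
where $d$ is the distance to the boundary. These arguments need an exterior sphere.

For very irregular domains, Flucher–Garroni–Müller [FGM] and Pistoia–Rey [PR] showed that a single bubble of a subcritical approximation can concentrate on the boundary. That phenomenon comes from a boundary point near which the Robin function does not tend to infinity, and Lipschitz domains have no such points. To our knowledge, it was not known whether the boundary estimate and the energy bound hold in Lipschitz domains, or even in $C^1$ domains.

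We answer both questions. Solutions of (1.1) are understood to lie in $C^2(\Omega)\cap C(\overline\Omega)$; they then belong to $H^1_0(\Omega)$.

**Theorem 1.1.** *Let $n\ge3$ and $\theta<n-1$. There exist a bounded Lipschitz domain $\Omega\subset\mathbb R^n$, homeomorphic to a ball and with $0\in\partial\Omega$, and a constant $C$ with the following properties.*

*(i) For every $k\ge1$, problem (1.1) has a solution $u_k$ with*
$$
k/C\le\int_\Omega|\nabla u_k|^2\le Ck .
$$
*Moreover $u_k(x_k)\to\infty$ for some points $x_k\to0$.*

*(ii) A subsequence of $u_k$ converges locally uniformly in $\overline\Omega\setminus\{0\}$ to a positive solution $u$ of the equation that vanishes on $\partial\Omega\setminus\{0\}$. Along a sequence $y_j\to0$,*
$$
|y_j|/C\le d(y_j)\le\tfrac34|y_j|,\qquad u(y_j)\ge|y_j|^{-\theta}/C .
$$

*The domain can be taken to coincide with a ball outside an arbitrarily small neighborhood of $0$.*

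Here a Lipschitz domain is one that lies locally above a Lipschitz graph. Thus the boundary estimate, the energy bound and (1.2) all fail in this class. Part (i) may be compared with Brendle's example [B] for the Yamabe equation: compactness fails for one fixed equation.

**Theorem 1.2.** *There exists $L_0=L_0(n)>0$ with the following property. Let $\Omega$ be a bounded domain whose boundary is locally a graph with Lipschitz constant at most $L_0$, for instance a $C^1$ domain. Then there exist $\delta,C>0$, depending only on $\Omega$, such that every solution of (1.1) satisfies*
$$
u\le C\quad\text{in }\{d<\delta\},\qquad\int_\Omega|\nabla u|^2\le C .
$$

We do not determine the optimal $L_0$.

The mechanism behind Theorem 1.1 is as follows. A bubble near a flat boundary is pushed in the normal direction, and a larger bubble nearby adds a small tangential pull. The resulting force has a positive component along a suitable direction almost parallel to the boundary. A very thin spike, running from the bubble to the boundary in that direction, cancels the force and barely changes the values of the Green function. Parallel spikes at all scales leave the boundary a Lipschitz graph, and they hold a chain of bubbles of any length.

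Section 2 collects known facts and a nondegenerate solution outside a ball in the half-space. Section 3 proves Theorem 1.2. There we represent a normalized blow-up limit by Green functions and contradict the Pohozaev identity, as in Li [L] for interior points and [X] for boundary points. Section 4 constructs the domain and estimates its Green function. Section 5 proves Theorem 1.1 by a finite-dimensional reduction that is uniform in the number of bubbles. Chains of bubbles go back to Schoen [S]. For the reduction see Bahri–Li–Rey [BLR], and for the use of local Pohozaev identities as reduced equations see Peng–Wang–Yan [PWY].

## 2. Preliminaries

We write
$$
a=\tfrac{n-2}2,\qquad p=\tfrac{n+2}{n-2},\qquad N(t)=n(n-2)t_+^p,\qquad\Gamma(x,y)=|x-y|^{2-n},
$$
and define $c_n$ by $-\Delta_x\Gamma=c_n\delta_y$. Green functions $G$ have singular part $\Gamma$ and are extended by zero, and $\mathcal Gf=c_n^{-1}\int G(\cdot,y)f(y)\,dy$. With $\bar y=(y',-y_n)$, the Green function of $\mathbb R^n_+$ is
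$$
G_0(x,y)=\Gamma(x,y)-\Gamma(x,\bar y)\asymp\frac{x_ny_n}{|x-y|^{n-2}|x-\bar y|^2}.\tag{2.1}
$$
The weight $\omega(x)=x_n(1+|x|)^{-n}$ is comparable to $\mathcal G_0\mathbf 1_B$ for any fixed ball $B\Subset\mathbb R^n_+$. We use the Kato norm
$$
[V]=\sup_x\int\Gamma(x,y)|V(y)|\,dy,
$$
which is invariant under $V\mapsto\mu^{-2}V((\cdot-\xi)/\mu)$.

**Lemma 2.1.** *(i) If $f\ge0$ and $w=\mathcal G_0f$, then $\mathcal G_0(|V|w)\le C[V]\,w$.*

*(ii) If $|V_i|\le C(1+|x|)^{-4}$, then $[V_i]$ is bounded. If also $V_i\to0$ locally in measure, then $[V_i]\to0$.*

*Proof.* Part (i) follows by integrating the 3G inequality (cf. [CFZ])
$$
G_0(x,z)G_0(z,y)\le C\big(\Gamma(x,z)+\Gamma(z,y)\big)G_0(x,y).
$$
To check it, assume by symmetry that $|x-z|\le|z-y|$. Then (2.1) gives $G_0(z,y)/G_0(x,y)\le Cz_n/x_n$ and $G_0(x,z)z_n/x_n\le C\Gamma(x,z)$. Part (ii) follows from $[V]\le C(\|V\|_{L^{n/3}}+\|V\|_{L^n})$ and dominated convergence. ∎

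For a ball $B$ centered at $\xi$, put $b_0=x-\xi$, $X_0=b_0\cdot\nabla+a$, and $b_l=e_l$, $X_l=\partial_l$ for $1\le l\le n$. For $\lambda\ge0$ define
$$
\mathcal P_l(u,\lambda)=\int_{\partial B}X_lu\,\partial_\nu u-(b_l\cdot\nu)\Big(\tfrac12|\nabla u|^2-\tfrac{\lambda}{p+1}uN(u)\Big).
$$
Integration by parts gives the following standard identities.

**Lemma 2.2 (Pohozaev identity).** *If $u\in C^2(\overline B)$, then*
$$
\mathcal P_l(u,\lambda)=\int_B(\Delta u+\lambda N(u))X_lu .
$$
*If $R$ is harmonic near $\overline B$, then*
$$
\mathcal P_l\big(m\Gamma(\cdot,\xi)+R,\,0\big)=-c_nm\,X_lR(\xi).
$$

Let $U(y)=(1+|y|^2)^{-a}$, so that $-\Delta U=N(U)$, and let $Z_l=X_lU$ with $\xi=0$. We use the following known results.

**Lemma 2.3.** *(a) (Schoen; see [LZ].) A positive solution of $-\Delta u=N(u)$ in $B_{3R}$ satisfies $\sup_{B_R}u\cdot\inf_{B_{2R}}u\le C(n)R^{2-n}$.*

*(b) (Gidas–Spruck [GS].) A nonnegative solution $u\in C^2(\mathbb R^n_+)\cap C(\overline{\mathbb R^n_+})$ that vanishes on $\partial\mathbb R^n_+$ is identically zero.*

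*(c) (Moser iteration.) There is $\epsilon_0(n)>0$ such that a positive solution with $\int_{B_{2R}}u^{p+1}\le\epsilon_0$ satisfies $u\le C(n)R^{-a}$ in $B_R$.*

*(d) (See [BE].) A solution of $-\Delta\phi=N'(U)\phi$ in $\mathbb R^n$ with $|\phi|\le CU$ is a linear combination of $Z_0,\dots,Z_n$.*

The next lemma is a conformal image of a known fact about annuli (cf. [GGPS]).

**Lemma 2.4.** *There is a ball $B_*=B_{\rho_*}(e_n)$, $0<\rho_*<1$, such that $D_*=\mathbb R^n_+\setminus\overline{B_*}$ carries a positive solution $v$ of $-\Delta v=N(v)$ with the following properties.*

*(i) $v=0$ on $\partial D_*$, $v\le C\omega$, and for some $c_*>0$,*
$$
v(x)=2(n-2)c_*\,x_n|x|^{-n}(1+o(1))\quad\text{as }|x|\to\infty .
$$

*(ii) If $-\Delta\phi=N'(v)\phi$ in $D_*$, $\phi=0$ on $\partial D_*$ and $|\phi|\le C\omega$, then $\phi=0$.*

*Proof.* Every annulus $\{e^{-T}<|y|<e^T\}$ is Möbius equivalent to some $D_*$. By the Kelvin transform and the Hopf lemma, it suffices to find a nondegenerate radial solution in one annulus.

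Write the solution as $|y|^{-a}\varphi(\log|y|)$, where $\varphi''=a^2\varphi-N(\varphi)$. For large $h$, the even solution with $\varphi(0)=h$ has positive Hamiltonian. So it vanishes at a first time $T(h)>0$, and $\varphi'<0$ on $(0,T]$. The function $T(h)$ is continuous and tends to $0$ as $h\to\infty$.

Let $\Lambda_1<\Lambda_2$ be the first two Dirichlet eigenvalues of $-\partial_t^2+a^2-N'(\varphi)$ on $(-T,T)$. The odd solution $\varphi'$ of the linearized equation has no zero in $(0,T]$, so $\Lambda_2>0$. By separation of variables, the solution is nondegenerate unless $\Lambda_1=-l(l+n-2)$ for some integer $l\ge0$. Testing with $\varphi$ gives $\Lambda_1\le-(p-1)(\pi/2T)^2$. Hence $\Lambda_1$ is a nonconstant continuous function of $h$, and we choose $h$ so that it avoids these values. ∎

## 3. An upper bound near the boundary

We first rule out the possible concentration limits in a half-space.

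**Lemma 3.1.** *Let $Z\subset\{x_n\ge1/2\}$ be nonempty and locally finite. Suppose that*
$$
g=bx_n+\sum_{y\in Z}m_yG_0(\cdot,y),\qquad b\ge0,\quad m_y>0,
$$
*converges in $\mathbb R^n_+\setminus Z$. Then for some $\xi\in Z$ the function $R_\xi=g-m_\xi\Gamma(\cdot,\xi)$ satisfies $(R_\xi(\xi),\nabla R_\xi(\xi))\ne0$.*

*Proof.* Almost every point of $\partial\mathbb R^n_+$ has distinct distances to the points of $Z$. Take such a point as the origin, and let $\xi$ be the nearest point of $Z$. For $\mathcal D=x\cdot\nabla_x+a$ we have
$$
\mathcal D\Gamma(x,y)=a(|y|^2-|x|^2)|x-y|^{-n}.
$$
Since $|\bar y|=|y|$,
$$
\mathcal DR_\xi(\xi)=\frac n2b\,\xi_n+a\sum_{y\ne\xi}m_y(|y|^2-|\xi|^2)\big(|\xi-y|^{-n}-|\xi-\bar y|^{-n}\big).
$$
This is positive unless $b=0$ and $Z=\{\xi\}$. In that case $R_\xi(\xi)=-m_\xi\Gamma(\xi,\bar\xi)<0$. ∎

**Proposition 3.2.** *There are $L_0,\delta_0,C_0>0$, depending only on $n$, with the following property. Let $\psi$ have Lipschitz constant at most $L_0$, with $\psi(0)=0$. Suppose $u\in C(B_1)$ vanishes where $x_n\le\psi(x')$, and is a positive solution of $-\Delta u=N(u)$ where $x_n>\psi(x')$. Then $u\le C_0$ in $B_{\delta_0}$.*

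*Proof.* Otherwise there are $\psi_i$ with Lipschitz constants at most $1/i$, and solutions $u_i$ with $\sup_{B_{1/i}}u_i>i^a$. For $\zeta$ on the graph of $\psi_i$ with $|\zeta|\le1/2$, put
$$
s_i(\zeta)=\sup\big\{s\le1/4:\ s^a\max\nolimits_{\overline{B_s(\zeta)}}u_i\le1\big\}.
$$
Then $\inf s_i>0$ and $s_i(0)\le1/i$.

We use a doubling argument as in [PQS]. Start at $\zeta=0$. Whenever possible, replace $\zeta$ by a point $\zeta'$ of the graph with
$$
|\zeta'-\zeta|\le\tfrac i4s_i(\zeta),\qquad s_i(\zeta')<\tfrac12s_i(\zeta).
$$
The process stays in $\overline{B_{1/2}}$ and stops at some $\zeta_i$. Replace $u_i$ by $s^au_i(\zeta_i+s\,\cdot)$, where $s=s_i(\zeta_i)$. The rescaled graphs $\Sigma_i$ converge locally to $\partial\mathbb R^n_+$, and
$$
\max_{\overline{B_1}}u_i=1,\qquad u_i\le2^a\ \text{ in }B_{1/2}(\zeta)\quad\text{for }\zeta\in\Sigma_i\cap B_{i/4}.\tag{3.1}
$$

Near such a point $\zeta$, the function $u_i$ solves a linear equation $-\Delta u_i=V_iu_i$ with $0\le V_i\le C$. Dividing by a positive solution in a small ball puts this equation in divergence form. The Carleson estimate [CFMS], the boundary Hölder estimate and the Harnack inequality then give $c,\gamma,C>0$, depending only on $n$, such that
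$$
u_i(x)\le C\operatorname{dist}(x,\Sigma_i)^\gamma\,u_i(\zeta+e_n/4)\quad\text{in }B_c(\zeta).\tag{3.2}
$$
If $u_i$ were locally bounded in $\mathbb R^n_+$, then (3.1) and (3.2) would produce a nonzero limit contradicting Lemma 2.3(b). So, along a subsequence, $u_i(x_i)\to\infty$ with $x_i\to x_*\in\mathbb R^n_+$.

Put $\lambda_i=u_i(e_n/4)$ and $g_i=u_i/\lambda_i$. By (3.1) and the Harnack inequality, $g_i\asymp1$ near $e_n/4$. Being positive and superharmonic, the $g_i$ are then bounded in $L^1_{\rm loc}(\mathbb R^n_+)$ and locally bounded away from zero. Lemma 2.3(a) gives $u_i\le C_K/\lambda_i$ on each compact $K\subset\mathbb R^n_+$. In particular $\lambda_i\to0$.

Along a subsequence, $g_i\to g$ in $L^1_{\rm loc}$, and the measures $\pi_i=-\Delta g_i=N(u_i)/\lambda_i$ converge weakly to $\pi=-\Delta g$. Moreover,
$$
\int_Eu_i^{p+1}\le C_K\,\pi_i(E)\quad\text{for }E\subset K.
$$
Suppose $x$ is interior to $K$ and $\pi(\{x\})<\epsilon_0/(2C_K)$. By Lemma 2.3(c), $u_i$ is bounded near $x$. By the Harnack inequality so is $g_i$. Since $-\Delta g_i=\lambda_i^{p-1}N(g_i)$, the limit $g$ is harmonic near $x$ and the convergence there is in $C^1$.

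Hence $\pi$ is carried by a locally finite set $Z$ of atoms, and $x_*\in Z$. By (3.1), $Z\subset\{x_n\ge1/2\}$. By (3.2), $g$ vanishes continuously on $\partial\mathbb R^n_+$. The Riesz and Herglotz representations show that $g$ has the form considered in Lemma 3.1.

On a small ball centered at any $\xi\in Z$, Lemma 2.2 gives $\mathcal P_l(g_i,\lambda_i^{p-1})=0$ for all $l$. In the limit, $R_\xi(\xi)=0$ and $\nabla R_\xi(\xi)=0$. This contradicts Lemma 3.1. ∎

*Proof of Theorem 1.2.* Proposition 3.2, scaling and a finite covering give $u\le C$ in $\{d<\delta\}$. Cover $\{d\ge\delta\}$ by finitely many balls $B_R$ with $B_{3R}\Subset\Omega$. The Green representation in $B_{3R}$ gives $\int_{B_R}u^p\le CR^{n-2}\inf_{B_{2R}}u$. By Lemma 2.3(a), $\int_{B_R}u^{p+1}\le C$. Finally, $\int_\Omega|\nabla u|^2=n(n-2)\int_\Omega u^{p+1}$. ∎

## 4. A Lipschitz domain and its Green function

We work in the half-space and pass to a bounded domain at the end. Fix $\theta<n-1$ and put
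$$
P=e_1+e_n,\qquad Q=e_1+e_2,\qquad M(x)=2(n-2)x_n|x-Q|^{-n},
$$
$$
A=(n-2)2^{\frac n2-1}\ge\sqrt2,\qquad q_-=\frac1{8A},\qquad q_+=\frac34 .
$$
Given $r\in(0,1)$, $t_0>0$, $k\ge1$ and $q\in[q_-,q_+]^k$, define
$$
t_j=\frac{t_0}{q_1\cdots q_j},\qquad m_j=t_jr^{(n-1)j},\qquad1\le j\le k.
$$
Away from their centers, our solutions will resemble $t_0M+\sum_im_iG_0(\cdot,r^iP)$. The rescaled regular part of this function at its $j$th pole is
$$
R_j^0(x)=\frac{t_0}{t_j}r^{-j}M(r^jx)+\sum_{1\le i\le k,\ i\ne j}\frac{m_i}{m_j}G_0(x,r^{i-j}P)-\Gamma(x,\bar P).
$$

**Lemma 4.1.** *There exist $r\in(0,10^{-2})$ with $8A\le\min\{r^{-1/2},r^{\theta+1-n}\}$, a vector $e=-\cos\alpha\,e_1+\sin\alpha\,e_n$ with $0<\alpha<\pi/2$, and $\kappa\in(0,1)$ such that, for all $k,q,j$,*
$$
R_j^0(P)\le-\kappa\ \text{ if }q_j=q_-,\qquad R_j^0(P)\ge\kappa\ \text{ if }q_j=q_+,
$$
$$
\nabla R_j^0(P)\in\mathcal F:=\{F\in\mathbb R^n:\ F\cdot e\le-\kappa,\ |F|\le1/\kappa\}.
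$$

*Proof.* Near the origin, write $M=x_ng_0(x)$ and $G_0(x,P)=x_ng_i(x)$ for $i\ge1$. These $g_i$ are smooth, and
$$
g_i(0)=2^{2-n}A,\qquad\partial_1g_i(0)=\tfrac n2g_i(0)>0\qquad(i\ge0).
$$
The term of $R_j^0$ with index $0\le i<j$ equals $\frac{t_i}{t_j}x_ng_i(r^{j-i}x)$. The term with index $i>j$ is $O((8Ar^n)^{i-j})$ in $C^1$ near $P$. At $x=P$ we have $\Gamma(x,\bar P)=2^{2-n}$ and $\partial_1\Gamma(x,\bar P)=0$.

Put $\Sigma_j=\sum_{0\le i<j}t_i/t_j$, so that $q_j\le\Sigma_j\le4q_j$. For small $r$, with constants depending only on $n$,
$$
R_j^0(P)=2^{2-n}(A\Sigma_j-1)+O(r),\qquad\partial_1R_j^0(P)\ge cr-Cr^n,\qquad|\nabla R_j^0(P)|\le C.
$$
Now $4Aq_-=1/2$ and $Aq_+>1$. Choose $r$ small, then $\alpha$, then $\kappa$. ∎

From now on $r,e,\kappa$ are fixed. We have
$$
\frac{t_i}{t_j}\le(3/4)^{j-i}\quad(i<j),\qquad\frac{t_i}{t_j}\le r^{-(i-j)/2}\quad(i>j).\tag{4.1}
$$

Let $\ell=\{-se:s\ge0\}$. For $z,z'\notin\ell$ define
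$$
h(z,z')=\int_0^\infty\Gamma(z,-se)\Gamma(z',-se)\,ds,\qquad\Phi(z)=\nabla_zh(z,z')\big|_{z'=z}.
$$
The field $\Phi$ describes the force exerted by a thin spike on a bubble near its tip.

**Lemma 4.2.** *There is a bounded open set $O$ with $\overline O\cap\ell=\emptyset$ such that $\Phi(\partial O)\cap\mathcal F=\emptyset$ and $\deg(\Phi,O,-\kappa e)\ne0$.*

*Proof.* Write $z=te+z^\perp$. Since $\Phi=\frac12\nabla\int_t^\infty(s^2+|z^\perp|^2)^{2-n}ds$,
$$
\Phi\cdot e=-\tfrac12|z|^{4-2n},\qquad\Phi^\perp=-(n-2)z^\perp\int_t^\infty(s^2+|z^\perp|^2)^{1-n}ds .
$$
By the first formula, $|z|$ is bounded above and below on $\Phi^{-1}(\mathcal F)$. By the second, $|\Phi|\to\infty$ as $z$ approaches a point of $\ell\setminus\{0\}$. So $\Phi^{-1}(\mathcal F)$ is a compact subset of $\mathbb R^n\setminus\ell$, and we take for $O$ a small neighborhood of it.

The equation $\Phi=-\kappa e$ has exactly one solution, which lies on the positive $e$-axis. In coordinates $(t,z^\perp)$, the derivative of $\Phi$ there is diagonal with nonzero entries. ∎

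Fix a compact set $K\subset\mathbb R^n\setminus\ell$ containing $\overline O$ in its interior. For small $\tau>0$, let $\mathcal C$ be the closed circular cone with vertex $0$, axis $-e$ and half-angle $\tau^2$. Put
$$
S=P+\overline{B_\tau}+\mathcal C,\qquad D=\mathbb R^n_+\setminus\bigcup_{j\ge1}r^jS .
$$
Since $\tau^2<\alpha$, the closed set $\mathbb R^n\setminus D$ is invariant under translations by elements of $\mathcal C$. Hence $D$ is the epigraph of a Lipschitz function in the direction $e$.

The set $S\cap\mathbb R^n_+$ lies within distance $C\tau$ of the segment $I=(P+\ell)\cap\overline{\mathbb R^n_+}$, and
$$
I\subset\{x_1\ge1,\ x_2=0,\ 0\le x_n\le1\}.
$$
In particular, $D$ coincides with $\mathbb R^n_+$ near $Q$ and near infinity.

For small $\varepsilon>0$ we also remove a ball and a thin stalk joining it to the boundary:
$$
E_\varepsilon=Q+\varepsilon\big(\overline{B_*}\cup\{|y'|\le\varepsilon,\ 0\le y_n\le1\}\big),\qquad\Omega=D\setminus E_\varepsilon .
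$$
Then $\Omega$ is a Lipschitz domain homeomorphic to a ball. Let $G$ be its Green function.

Define $\delta=\delta(\tau)$, $\sigma$ and $\sigma_1$ by
$$
\delta\int_{-1}^1(\tau^2+s^2)^{-a}ds=1,\qquad\sigma^{2n-4}=\delta,\qquad\sigma_1=\sigma^{n-1}\log\frac1\sigma .
$$
Thus $\delta\asymp\tau^{n-3}$ if $n\ge4$, and $\delta\asymp1/\log(1/\tau)$ if $n=3$. As $\tau\to0$, we have $\tau=o(\sigma^2)$ and $\sigma_1=o(\sigma)$. The bubbles will be centered in the sets
$$
\Xi_j=r^j(P+\sigma K).
$$
In the rest of this section, constants are independent of $\tau$, $\varepsilon$, $k$, $q$ and all indices.

We use the barrier $\Theta=\delta\int_I\Gamma(\cdot,\zeta)\,ds(\zeta)$. It satisfies
$$
\Theta\ge c\ \text{ on }S\cap\mathbb R^n_+,\qquad\Theta\le C\sigma_1\ \text{ at distance at least }c\sigma\text{ from }I.\tag{4.2}
$$
For a closed set $E$, let $T_E(x,y)$ be $G_0(x,y)$ minus the Green function of $\mathbb R^n_+\setminus E$. This kernel is symmetric. As a function of $x$ it is the réduite of $G_0(\cdot,y)$ on $E$, that is, the infimum of the nonnegative superharmonic functions in $\mathbb R^n_+$ that majorize $G_0(\cdot,y)$ on $E$. It is monotone and countably subadditive in $E$; see [AG].

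**Lemma 4.3.** *As $\tau\to0$, uniformly for $z,z'\in K$,*
$$
T_S(P+\sigma z,P+\sigma z')=\sigma\big(h(z,z')+o(1)\big).
$$

*Proof.* Put $y=P+\sigma z'$, $\zeta_s=P-se$ and $\varphi(s)=\Gamma(\zeta_s,y)$. Then $\varphi(s)\asymp(\sigma+s)^{2-n}$ for $s\ge0$. Fix a small $\eta>0$, let $|I|$ be the length of $I$, and set
$$
g_-(x)=\delta\int_0^{1/2}\Gamma(x,\zeta_s)\varphi(s)\,ds,\qquad g_+(x)=\delta\int_{-\eta\sigma}^{2|I|}\Gamma(x,\zeta_s)\varphi(s)\,ds .
$$
We will use
$$
\delta\int_{\sigma^2\le|s|\le C}|s|^{2-n}ds\le C\sigma^2\log\frac1\sigma\to0.\tag{4.3}
$$
It implies that $\delta\int_{|s|\le\sigma^2}(\tau^2+s^2)^{-a}ds\to1$.

*Upper bound.* A point $x\in S\cap\mathbb R^n_+$ is within $\tau(1+C\tau)$ of its projection $\zeta_{s_0}$ on the line containing $I$. For $|s-s_0|\le\sigma^2$ we have $\varphi(s)=(1+O(\sigma))\Gamma(x,y)$. Integrating over this interval alone gives $g_+(x)\ge(1-o(1))\Gamma(x,y)$. Since $g_+$ is positive and superharmonic,
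$$
T_S(\cdot,y)\le(1+o(1))g_+ .
$$

*Lower bound.* Let $x\in\partial S\cap\mathbb R^n_+$, and now let $\zeta_{s_0}$ be the nearest point of the ray $P+\ell$. Then $|x-\zeta_s|^2\ge\tau^2+(s-s_0)^2$ for $s\ge0$. So the interval $|s-s_0|\le\sigma^2$ contributes at most $(1+o(1))\Gamma(x,y)$ to $g_-(x)$. For the other values of $s$,
$$
|s-s_0|^{2-n}\frac{\varphi(s)}{\varphi(s_0)}\le C\big(|s-s_0|^{2-n}+(\sigma+s)^{2-n}\big),
$$
and by (4.3) they contribute $o(\varphi(s_0))$. Thus $g_-\le(1+o(1))\Gamma(\cdot,y)$ on $\partial S\cap\mathbb R^n_+$.

On the same set, $T_S(\cdot,y)=G_0(\cdot,y)\ge\Gamma(\cdot,y)-C$. On $\partial\mathbb R^n_+$ we have $g_-\le C\sigma_1$. The maximum principle gives
$$
T_S(\cdot,y)\ge(1-o(1))g_--C\Theta-C\sigma_1\quad\text{in }\mathbb R^n_+\setminus S .
$$

Evaluate both bounds at $P+\sigma z$ and substitute $s=\sigma s'$. The lemma follows from (4.2) and $\sigma_1=o(\sigma)$, on letting $\tau\to0$ and then $\eta\to0$. ∎

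Next, let $w_S$ be the réduite of $x_n$ on $S$. By (4.2), $w_S\le C\Theta$. Also, $w_S$ is harmonic off $S$ and vanishes on $\partial\mathbb R^n_+\setminus S$. The boundary gradient estimate near $0$, and near infinity after a Kelvin transform, shows that $w_S\le C\sigma_1\omega$ on $\bigcup_{j\in\mathbb Z}\Xi_j$. By scaling, the réduite $w_i$ of $x_n$ on $r^iS$ satisfies
$$
w_i\le C\sigma_1\frac{r^{j+ni}}{(r^i+r^j)^n}\quad\text{on }\Xi_j.\tag{4.4}
$$

**Lemma 4.4.** *If $\varepsilon^n\le\sigma_1$, $j,l\ge1$, $x\in\Xi_j$ and $y\in\Xi_l$, then*
$$
0\le G_0(x,y)-G(x,y)-\mathbf 1_{\{j=l\}}T_{r^jS}(x,y)\le C\sigma_1(1+|j-l|)\frac{r^{j+l}}{(r^j+r^l)^n}.
$$

*Proof.* The lower bound is monotonicity. If $i\ne l$, then (2.1) gives
$$
G_0(\zeta,y)\le C\zeta_n\,r^l(r^i+r^l)^{-n}\quad\text{for }\zeta\in r^iS\cap\mathbb R^n_+ .
$$
By (4.4),
$$
T_{r^iS}(x,y)\le C\sigma_1\frac{r^{j+l}\,r^{ni}}{(r^i+r^j)^n(r^i+r^l)^n}.
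$$
By symmetry this also holds if $i\ne j$. The sum over $i$ of the right side is bounded by the asserted quantity.

Finally, $E_\varepsilon\subset B_{3\varepsilon}(Q)$. Comparison with a multiple of $M$ gives $T_{E_\varepsilon}(x,y)\le C\varepsilon^nr^{j+l}$. The upper bound follows by subadditivity. ∎

Extend the function $v$ of Lemma 2.4 by zero, and put
$$
t_0=c_*\varepsilon^{n/2},\qquad\mathcal B_0=B_{\sqrt\varepsilon}(Q),\qquad f_0=N\Big(\varepsilon^{-a}v\Big(\frac{\cdot-Q}\varepsilon\Big)\Big)\mathbf 1_{\mathcal B_0},\qquad W_0=\mathcal Gf_0 .
$$

**Lemma 4.5.** *For fixed $\tau$, we have $\varepsilon^aW_0(Q+\varepsilon y)\to v(y)$ almost everywhere as $\varepsilon\to0$. If $\varepsilon$ is small depending on $\tau$, then*
$$
|W_0-t_0M|\le C\sigma_1\,j\,t_0r^j\quad\text{on }\Xi_j,\quad j\ge1 .
$$

*Proof.* Let $W'$ be the Green potential of $f_0$ in $\mathbb R^n_+\setminus E_\varepsilon$. The function $v$ is the Green potential of $N(v)$ in $D_*$. We obtain $\varepsilon^aW'(Q+\varepsilon y)$ from it in two steps.

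First we cut off the source at $|y|=\varepsilon^{-1/2}$. By Lemma 2.1, this changes the potential by $o(1)\omega$. Then we remove the stalk. This lowers the potential by a harmonic function bounded by $C\delta(\varepsilon)\int_0^1\Gamma(y,se_n)\,ds$. That harmonic function tends to zero off the axis. It is $o(1)\omega$ for $|y|\ge4$, since it vanishes on the flat boundary.

Hence $\varepsilon^aW'(Q+\varepsilon y)\to v$ almost everywhere. By Lemma 2.4(i), also $W'=(1+o(1))t_0M$ uniformly for $|x-Q|\ge1/2$.

In particular, $W'\le Ct_0x_n$ on the spikes. By the maximum principle,
$$
0\le W'-W_0\le Ct_0\min\Big\{x_n,\ \sum_{i\ge1}w_i\Big\}.
$$
Both assertions follow, the second by (4.4). ∎

For $(q,z)\in[q_-,q_+]^k\times\overline O^k$, put $\xi_j=r^j(P+\sigma z_j)$ and
$$
R_j(x)=\frac{r^{(n-2)j}}{m_j}\Big(W_0+\sum_{i=1}^km_iG(\cdot,\xi_i)-m_j\Gamma(\cdot,\xi_j)\Big)(\xi_j+r^jx).
$$
Let
$$
\eta_0=\tfrac14\min\{\kappa,\ \operatorname{dist}(\Phi(\partial O),\mathcal F)\}>0 .
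$$

**Proposition 4.6.** *One can fix $\tau>0$ so that, for all sufficiently small $\varepsilon$ and all $k,q,z,j$,*
$$
|R_j(0)-R_j^0(P)|+|\nabla R_j(0)-\nabla R_j^0(P)+\Phi(z_j)|\le\eta_0 .
$$

*Proof.* In $R_j$, replace $W_0$ by $t_0M$ and $G(\cdot,\xi_i)$ by $G_0(\cdot,\xi_i)-\mathbf 1_{\{i=j\}}T_{r^jS}(\cdot,\xi_j)$. The error is harmonic in a ball $B_{c\sigma}(0)$. By Lemmas 4.4 and 4.5 and (4.1), it is at most
$$
C\sigma_1\Big(j\,\frac{t_0}{t_j}+\sum_{i=1}^k(1+|i-j|)\,\frac{t_i}{t_j}\,\frac{r^{ni}}{(r^i+r^j)^n}\Big)\le C\sigma_1 .
$$
Its gradient at $0$ is therefore $O(\sigma_1/\sigma)=o(1)$.

By Lemma 4.3 and interior estimates for harmonic functions, the term $-T_{r^jS}$ contributes $O(\sigma)$ to the value and $-\Phi(z_j)+o(1)$ to the gradient.

In the remaining terms, moving every $\xi_i$ to $r^iP$ changes the value and the gradient by $O(\sigma)$, again by (4.1). What is left is $R_j^0(P)$ and $\nabla R_j^0(P)$. ∎

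## 5. Chains of bubbles and proof of Theorem 1.1

Fix $\tau$ as in Proposition 4.6, small enough that $\sigma|z|\le10^{-2}$ on $K$. In this section constants may depend on $\tau$, and $o(1)$ refers to $\varepsilon\to0$. **All estimates are uniform in $k$, $q$, $z$ and $j$.**

Fix $\varrho\in(0,10^{-2})$ such that the balls $B_{4\varrho r^j}(\xi_j)$ are always disjoint and contained in $\Omega$. For $1\le j\le k$ put
$$
\mu_j=m_j^{1/a},\qquad U_j=\mu_j^{-a}U\Big(\frac{\cdot-\xi_j}{\mu_j}\Big),\qquad\mathcal B_j=B_{\varrho r^j}(\xi_j),\qquad f_j=N(U_j)\mathbf 1_{\mathcal B_j}.
$$
Also put $\mu_0=\varepsilon$ and $\xi_0=Q$. By (4.1), the ratios $\beta_j=\mu_j/r^j$ satisfy $\beta_j^a=t_jr^{nj/2}\le t_0r^j$. Hence
$$
\sum_{j\ge1}\beta_j=o(1).\tag{5.1}
$$
Define the approximate solution $W$ and the weight $w$ by
$$
f=\sum_{j=0}^kf_j,\qquad W=\mathcal Gf,\qquad w=\mathcal G_0f\ge W .
$$
Let $\mathcal X$ be the Banach space of continuous functions on $\Omega$ with finite norm
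$$
\|\phi\|=\sup_\Omega|\phi|/w .
$$

For $j\ge1$, the function $f_j$ is radial about $\xi_j$, and $c_n^{-1}\int f_j=m_j'$ with $m_j'=(1-O(\beta_j^2))m_j$. By the mean value property,
$$
\mathcal Gf_j=m_j'G(\cdot,\xi_j)\ \text{ outside }\mathcal B_j,\qquad\mathcal Gf_j=U_j+O(t_jr^j)\ \text{ in }\mathcal B_j.\tag{5.2}
$$
Here $t_jr^j=m_jr^{(2-n)j}$. The same formulas hold with $G_0$ in place of $G$. From (2.1) and Lemma 2.1 we obtain
$$
\mathcal G_0f_j\le C\frac{t_jr^{nj}x_n}{(|x|+r^j)^n}\ \text{ outside }\mathcal B_j,\qquad\mathcal G_0f_0\asymp\omega_\varepsilon:=\varepsilon^{-a}\omega\Big(\frac{\cdot-Q}\varepsilon\Big).
$$
Summing with (4.1) gives, for $j\ge1$,
$$
\sum_{i\ne j}\mathcal G_0f_i\le Ct_jr^j\ \text{ in }B_{3\varrho r^j}(\xi_j),\qquad w\asymp U_j,\quad W=U_j+O(t_jr^j)\ \text{ in }\mathcal B_j.\tag{5.3}
$$
It also gives
$$
w\le C\omega_\varepsilon+Ct_0(1+|x|)^{1-n}\ \text{ outside }\bigcup_{j\ge1}\mathcal B_j,\qquad\sum_{i\ge1}\mathcal G_0f_i\le Ct_0\,\omega_\varepsilon\ \text{ in }\mathcal B_0.\tag{5.4}
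$$

Consider a sequence $\varepsilon\to0$ with arbitrary $k,q,z$, and uniformly bounded functions $g$ on $\Omega$, extended by zero. We call $g$ *negligible* if, for every choice of indices $j=j(\varepsilon)\in\{0,\dots,k\}$,
$$
(g\mathbf 1_{\mathcal B_j})(\xi_j+\mu_j\,\cdot)\to0\quad\text{locally in measure.}
$$

**Lemma 5.1.** *We have $\|\mathcal G(gw^p)\|\le C\sup|g|$. If $g$ is negligible, then $\|\mathcal G(gw^p)\|\to0$. In particular,*
$$
\|\mathcal G(N(W)-f)\|=o(1).
$$

*Proof.* By Lemma 2.1(i) and $G\le G_0$, it suffices to estimate $[gw^{p-1}]$. Put $V_j=\mu_j^{-2}(1+|x-\xi_j|/\mu_j)^{-4}$. By (5.3) and (5.4),
$$
w^{p-1}\le C\sum_{j=0}^kV_j\mathbf 1_{\mathcal B_j}+CV_0\mathbf 1_{\mathbb R^n\setminus\mathcal B_0}+o(1)(1+|x|)^{-4}.
$$
The last two terms have Kato norm $o(1)$. If $j\ge1$ and $|x-\xi_j|\ge2\varrho r^j$, then
$$
\int_{\mathcal B_j}\Gamma(x,y)V_j(y)\,dy\le C\beta_j .
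$$
A given $x$ violates the distance condition for at most one $j$. So (5.1) gives
$$
[gw^{p-1}]\le C\max_{0\le j\le k}[gV_j\mathbf 1_{\mathcal B_j}]+o(1)\sup|g|.
$$
The first two assertions now follow from scaling and Lemma 2.1(ii).

The function $g=(N(W)-f)/w^p$ is bounded. It is negligible by (5.3) for $j\ge1$, and by (5.4) and Lemma 4.5 for $j=0$. This proves the last assertion. ∎

Fix a smooth radial function $\chi\ge0$, not identically zero, supported in the unit ball. For $1\le j\le k$ and $0\le l\le n$ set
$$
Y_{jl}=\mu_j^{-a-2}(\chi Z_l)\Big(\frac{\cdot-\xi_j}{\mu_j}\Big).
$$
Then $|Y_{jl}|\le Cf_j$. The matrix $\big(\int\chi Z_lZ_m\big)$ is diagonal and invertible. We write $|c|=\max|c_{jl}|$.

**Lemma 5.2.** *For small $\varepsilon$ and every $\psi\in\mathcal X$, the problem*
$$
\phi=\mathcal G\Big(N'(W)\phi+\sum c_{jl}Y_{jl}\Big)+\psi,\qquad\int Y_{jl}\phi=0\ \text{ for all }j,l,
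$$
*has a unique solution $(\phi,c)$, and $\|\phi\|+|c|\le C\|\psi\|$.*

*Proof.* Suppose the estimate fails. Then, along a sequence $\varepsilon\to0$, there are solutions with $\|\phi\|+|c|=1$ and $\|\psi\|\to0$. Choose any indices $j=j(\varepsilon)$ and consider
$$
\hat\phi(y)=\mu_j^a(\phi-\psi)(\xi_j+\mu_jy).
$$
After passing to a subsequence, there are two cases.

*Case $j\ge1$.* By (5.3) and interior estimates, a subsequence of $\hat\phi$ converges locally uniformly to a function $\phi_\infty$ satisfying
$$
-\Delta\phi_\infty=N'(U)\phi_\infty+\sum_lc_l\chi Z_l,\qquad|\phi_\infty|\le CU,\qquad\int\chi Z_l\phi_\infty=0,
$$
where $c_l=\lim c_{jl}$. Testing with $Z_m$ gives $c_m=0$ for all $m$. Lemma 2.3(d) then gives $\phi_\infty=0$.

*Case $j=0$.* By (5.4) and Lemma 4.5, a subsequence converges locally uniformly in $D_*$, away from the axis of the stalk, to a solution of $-\Delta\phi_\infty=N'(v)\phi_\infty$ with $|\phi_\infty|\le C\omega$. A segment is polar because $n\ge3$, so the equation holds in all of $D_*$. Near $\partial B_*$, the functions $\hat\phi$ are bounded, have bounded Laplacians, and vanish on the sphere and on the stalk. A radial barrier gives $|\hat\phi|\le C\operatorname{dist}(y,\partial B_*)$. So $\phi_\infty=0$ by Lemma 2.4(ii).

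It follows that $|c|\to0$ and that $|\phi|/w$ is negligible. Since $N'(W)\le Cw^{p-1}$, Lemma 5.1 and the equation give $\|\phi\|\to0$. This is a contradiction, and the estimate is proved.

For existence, fix all parameters and let $\mathcal L\phi=\mathcal G(N'(W)\phi)$. By interior estimates, $\mathcal L$ maps a bounded sequence to one with a pointwise convergent subsequence. By Lemma 2.1, it maps a bounded, pointwise convergent sequence to a norm convergent one. Thus $\mathcal L^2$ is compact, and $\mathrm{Id}-\mathcal L$ is Fredholm of index zero. Our problem adds equally many scalar unknowns and scalar constraints, so it also has index zero. The estimate gives injectivity, and hence solvability. ∎

**Proposition 5.3.** *For small $\varepsilon$ and all $k,q,z$, there are $u=W+\phi$ and $c$ such that*
$$
u=\mathcal G\Big(N(u)+\sum c_{jl}Y_{jl}\Big),\qquad\|\phi\|+|c|=o(1).\tag{5.5}
$$
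*For fixed $\varepsilon$ and $k$, the map $(q,z)\mapsto u$ is continuous into $C^1_{\rm loc}(\Omega)$.*

*Proof.* We impose $\int Y_{jl}\phi=0$ and apply Lemma 5.2 with
$$
\psi=\mathcal G(N(W)-f)+\mathcal G\big(N(W+\phi)-N(W)-N'(W)\phi\big).
$$
The first term is $o(1)$ by Lemma 5.1. If $\|\phi\|\le\eta\le1$, then
$$
|N'(W+\phi)-N'(W)|\le C\eta^{\min\{1,p-1\}}w^{p-1}.
$$
So, by Lemma 5.1, the second term has Lipschitz constant at most $C\eta^{\min\{1,p-1\}}$ on this ball. For a fixed small $\eta$ and all small $\varepsilon$, the contraction principle gives a unique solution with $\|\phi\|\le\eta$. It satisfies (5.5).

Now let $(q,z)$ converge, with $\varepsilon$ and $k$ fixed. The corresponding solutions are bounded by a fixed multiple of $(1+|x|)^{2-n}$ and have bounded Laplacians. So a subsequence converges in $C^1_{\rm loc}(\Omega)$, together with the constants $c$. The functions $W$ and $w$ converge pointwise. By dominated convergence, the limit solves the problem for the limiting parameters, with $\|\phi\|\le\eta$. Uniqueness gives continuity. ∎

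*Proof of Theorem 1.1.* For $1\le j\le k$ put
$$
\tilde u_j(x)=\frac{r^{(n-2)j}}{m_j}\,u(\xi_j+r^jx).
$$
In the annulus $\varrho<|x|<3\varrho$ we have $-\Delta\tilde u_j=\beta_j^2N(\tilde u_j)$. By (5.2), (5.3) and (5.5), the functions $\tilde u_j$ are uniformly bounded there, and
$$
\tilde u_j=|x|^{2-n}+R_j+o(1).
$$
By interior estimates, this expansion holds in $C^1$ near $\partial B_{2\varrho}$. Define, on that sphere,
$$
\mathcal R_j(q,z)=-c_n^{-1}\big(a^{-1}\mathcal P_0,\mathcal P_1,\dots,\mathcal P_n\big)(\tilde u_j,\beta_j^2).
$$
This is continuous in $(q,z)$. By Lemma 2.2,
$$
\mathcal R_j=(R_j(0),\nabla R_j(0))+o(1).
$$
Fix $\varepsilon$ small, independently of $k$. Proposition 4.6 then gives
$$
\big|\mathcal R_j-\big(R_j^0(P),\ \nabla R_j^0(P)-\Phi(z_j)\big)\big|\le2\eta_0.\tag{5.6}
$$

On $[q_-,q_+]^k\times\overline O^k$, join $(\mathcal R_j)_{j=1}^k$ linearly to the map
$$
\big(q_j-\tfrac12,\ -\kappa e-\Phi(z_j)\big)_{j=1}^k .
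$$
This homotopy has no zero on the boundary. Indeed, if $q_j=q_\pm$, the first component of the $j$th block has sign $\pm$, by Lemma 4.1 and (5.6). If $z_j\in\partial O$, the remaining components of that block are within $2\eta_0$ of $F-\Phi(z_j)$ for some $F$ in the convex set $\mathcal F$. They cannot vanish, by the choice of $\eta_0$.

By Lemma 4.2 and the product formula, the degree is nonzero. So for every $k$ there is $(q,z)$ with $\mathcal R_j=0$ for all $j$.

For these parameters, put $\hat u_j(y)=\mu_j^au(\xi_j+\mu_jy)$. Lemma 2.2 and (5.5) give
$$
\sum_lc_{jl}\int\chi Z_l\,X_m\hat u_j=0,\qquad0\le m\le n .
$$
By (5.3) and (5.5), $\hat u_j=U+o(1)$ uniformly on the unit ball. After an integration by parts, the matrix of this system is therefore close to $\big(\int\chi Z_lZ_m\big)$. Hence $c=0$, provided $\varepsilon$ was fixed small enough.

Thus $u_k:=u$ satisfies $u_k=\mathcal GN(u_k)$. It is nonnegative and nonzero, hence positive. Since $N(u_k)$ is bounded and decays, and $\Omega$ is Lipschitz, $u_k$ is a classical solution that vanishes continuously on $\partial\Omega$.

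The estimate $\hat u_j=U+o(1)$, together with $u_k\le2w$, (5.3) and (5.4), gives
$$
k/C\le\int_\Omega u_k^{p+1}\le Ck,\qquad u_k(\xi_j)\ge\frac1{2m_j}\quad(1\le j\le k).\tag{5.7}
$$
By the choice of $r$,
$$
t_0r^{(n-1)j}\le m_j\le t_0(8A)^jr^{(n-1)j}\le t_0r^{\theta j}.\tag{5.8}
$$
We may assume $\theta>0$. Then $u_k(\xi_k)\to\infty$, while $\xi_k\to0$.

The lower bound in (5.8), with (5.3) and (5.4), shows that the $u_k$ are uniformly bounded away from $0$ and are uniformly $O(|x|^{1-n})$ at infinity. By interior and boundary Hölder estimates, a subsequence converges locally uniformly in $\overline\Omega\setminus\{0\}$ to a solution $u$. We may also assume that, for each $j$, the centers $\xi_j$ converge to a point $y_j\in\Xi_j$. Then
$$
|y_j|\asymp r^j,\qquad4\varrho r^j\le d(y_j)\le0.73\,|y_j|,\qquad u(y_j)\ge|y_j|^{-\theta}/C,
$$
where the last inequality follows from (5.7) and (5.8).

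Finally, apply a Möbius transformation that maps $\mathbb R^n_+$ onto a ball and fixes $0$, together with the corresponding Kelvin transform. The equation and $\int u^{p+1}$ are preserved, and so is the Lipschitz property of the boundary (see [HMT]). The image of infinity is a smooth boundary point, at which the transformed solutions vanish continuously. The ratio $d(y_j)/|y_j|$ changes by a factor tending to $1$.

Since $\int|\nabla u_k|^2=n(n-2)\int u_k^{p+1}$, we obtain (i), and (ii) after discarding finitely many $y_j$. The set $\mathbb R^n_+\setminus\Omega$ is bounded, so a preliminary dilation places its image in any prescribed neighborhood of $0$. ∎
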